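\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[]{A proper surface group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hyperbolic surface group acts freely and properly on a product of two trivalent trees. This answers a question of Fisher, Larsen, Spatzier and Stover.
\end{abstract}
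\maketitle

Fisher, Larsen, Spatzier and Stover \cite{FLSS} asked the following; see also \cite{BFMV, Button19, Button26, Schwartz}.

\begin{ques}\label{q}
Does the fundamental group of a closed hyperbolic surface act properly on a finite product of locally finite trees?
\end{ques}

Write $T_d$ for the $d$-regular tree, and let
\[\Gamma=\langle a,b\mid [a,b]^2=1\rangle\]
be the orbifold group of a torus $\Sigma$ with one cone point of order 2. Using representations of Magnus \cite{Magnus}, Long and Reid embedded $\Gamma$ in $\PSL_2(\Z[1/6])$. The resulting action on $T_3\times T_4$ was the standard candidate until Brody \cite{Brody} showed that it is improper. If the Greenberg--Shalom hypothesis holds, then no finite product of groups $\PGL_2(\Q_p)$ contains a discrete surface group \cite{BFMV}. In the other direction, Button \cite{Button26} showed that any finite set of nontrivial elements of an orientable surface group can be made hyperbolic in a faithful minimal action on a locally finite tree. Buyalo, Dranishnikov and Schroeder \cite{BDS} embedded the hyperbolic plane quasi-isometrically, though not equivariantly, in $T_3\times T_3$.

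We show that the answer to Question \ref{q} is yes. In particular, the Long--Reid group has another action on $T_3\times T_4$ which is proper.

\begin{thm}\label{main}
For all $d,d'\geq 3$, the group $\Gamma$ acts properly on $T_d\times T_{d'}$, preserving the factors. The action can be chosen so that its orbit maps are quasi-isometric embeddings.
\end{thm}

\begin{cor}\label{surfaces}
The fundamental group of every closed hyperbolic surface acts freely and properly on $T_3\times T_3$, with orbit maps that are quasi-isometric embeddings. If the surface is orientable, the action can be chosen to preserve the factors.
\end{cor}

The number of trees and their valence are both optimal: in a proper factor-preserving action on a product of locally finite trees, a surface group acts faithfully on at least two factors \cite{FLSS}. Our actions are not given by matrices, and we claim nothing about the Greenberg--Shalom hypothesis or about the other representations of Magnus.

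The construction bends an action along $b$ by a random element of the centralizer of $b$. Bending is classical; see \cite{BGSS} for its use in locally compact groups. Fixed points of words in random tree automorphisms were studied by Ab\'ert and Vir\'ag \cite{AV} and by Ab\'ert and Glasner \cite{AG}, and Lemma \ref{few} is a quantitative adaptation of the induction on subwords in \cite{AV}.

\medskip

Setting $c=b^{-1}a^{-1}ba$, we have
\[\Gamma=\langle a,b,c\mid c^2=1,\ b^{-1}ab=ac\rangle=\langle a,b,c\mid c^2=1,\ a^{-1}ba=bc\rangle .\]
Thus there is an automorphism $\phi$ which exchanges $a$ and $b$ and fixes $c$. Call a word in $a^{\pm1},b^{\pm1},c$ \emph{reduced} if it has no subword
\[aa^{-1},\quad a^{-1}a,\quad cc,\quad b^{-1}a^ib,\quad b(ac)^ib^{-1}\qquad(i\in\Z),\]
where $(ac)^{-1}$ is spelled $ca^{-1}$. By Britton's lemma, a nonempty reduced word is nontrivial in $\Gamma$. Let $n_a,n_b,n_c$ count the letters $a^{\pm1}$, $b^{\pm1}$, $c$ of a word, and put $\ell=n_a+n_b$. Replacing $b^{-1}a^ib$ by $(ac)^i$, or $b(ac)^ib^{-1}$ by $a^i$, decreases $\ell$.

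The next theorem approximates the Bass--Serre tree of the first presentation by a locally finite tree. It is essential that $C$ does not depend on $N$.

\begin{thm}\label{approx}
For each $d\geq3$ there is a constant $C$ with the following property. For every odd $N\geq3$ there are a right action of $\Gamma$ on $T_d$ and a vertex $o$ such that every reduced word $u$ satisfies
\[\dist(o,ou)\geq Nn_b(u)-C\big(n_a(u)+n_c(u)\big).\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Take a constant $C$ that works for both $d$ and $d'$, and an odd $N>3C+1$. Act on both trees by Theorem \ref{approx}, precomposing the second action with $\phi$. Represent $g\in\Gamma$ by a word $u$ which minimizes $\ell$ and has no subword $cc$. Then $u$ and $\phi(u)$ are both reduced, and $n_c(u)\leq\ell(u)+1$. So the displacements of the two base vertices by $g$ add up to at least
\[(N-C)\ell(u)-2Cn_c(u)\geq (N-3C)\ell(u)-2C.\]
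The word length of $g$ in $a,b,c$ is at most $2\ell(u)+1$. Hence the orbit map is a quasi-isometric embedding, and the action is proper.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
In the preceding proof take $d=d'=3$, and use the same action from Theorem \ref{approx} twice. The action then extends to $\Gamma\rtimes\langle\phi\rangle$, with $\phi$ exchanging the factors. This is the orbifold group of the quotient of $\Sigma$ by a diagonal reflection. The quotient is a M\"obius band with mirror boundary and one right-angled corner. Its Euler characteristic is $-1/4$, and every torsion element is conjugate into the corner group $\langle c,\phi\rangle$.

The assignment $a\mapsto(123)$, $\phi\mapsto(12)(34)$ defines a homomorphism onto $A_4$ with $c\mapsto(14)(23)$. The preimage of $\langle(123)\rangle$ is therefore torsion-free of index 4, so it is the fundamental group of the closed surface of Euler characteristic $-1$. Every closed hyperbolic surface covers this one topologically, and the orientable covers correspond to subgroups of $\Gamma$.
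\end{proof}

It remains to prove Theorem \ref{approx}. Write $d=q+1$ and $N=2D+1$. From now on, constants and the meaning of ``large'' depend only on $q$, and never on $N$.

Let $\beta$ be a translation of $T_d$ of length 1, with axis $A$. Fix a vertex $o\in A$ and put $o_i=o\beta^i$. The \emph{level} of a vertex $y$ is $|y|=\dist(o,y)$. Parents, children and ancestors are taken with respect to the root $o$, and a vertex counts as its own ancestor. If $o_i$ is the vertex of $A$ nearest to $y$, put $\pr(y)=i$. Thus
\[|y|=|\pr(y)|+\dist(y,A),\qquad \pr(y\beta)=\pr(y)+1.\]

Let $b=\beta^N$. Let $c$ be an involution which fixes $o$, fixes no vertex of level 2, and satisfies $o_1c\neq o_{-1}$. (If $d$ is even, let $c$ pair off the neighbors of $o$. If $d$ is odd, let it fix each neighbor and pair off its children.) The elements $bc$ and $(bc)^{-1}$ send $o$ to $o_Nc$ and $o_{-N}$, which are at distance $2N$. So $bc$, like $b$, is a translation of length $N$ whose axis contains $o$. Hence there is an automorphism $a_0$ fixing $o$ with $a_0^{-1}ba_0=bc$.

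Now put $a=\kappa a_0$, where $\kappa$ is Haar-random in the compact group of automorphisms that fix $A$ pointwise and commute with $b$. Then $a^{-1}ba=bc$, so we have a random action of $\Gamma$. Both $a$ and $c$ preserve levels, and the relation gives
\begin{equation}\label{axis}
o_{-i}a=o_{-i},\qquad o_ia=o_ic\qquad(0\leq i\leq N).
\end{equation}

Concretely, number the edges leading away from $A$ at each vertex, in a $\beta$-invariant way. Then $\kappa$ is described by a permutation $\sigma_y$ of these numbers at each vertex $y$, subject to $\sigma_{yb}=\sigma_y$. Each $\langle b\rangle$-orbit has a unique vertex of least level, and these vertices form the set
\[\Omega=\{y:|\pr(y)|\leq D\}.\]
The \emph{variables} $\sigma_y$, for $y\in\Omega$, are independent and uniform. The vertex $ya$ depends only on the $\sigma_{y'}$ with $y'$ a proper ancestor of $y$. So the $\sigma$-algebra $\cF_n$ generated by the variables of level less than $n$ determines $a^{\pm1}$ on all vertices of level at most $n$. We call the vertices of $\Omega\setminus A$ \emph{free}. Children of free vertices are free.

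The \emph{track} of a word $u_1\cdots u_m$ from $y$ is the sequence of vertices $y,yu_1,\dots,yu_1\cdots u_m$. Its \emph{height} is the largest level it attains. We say that an $a$-step from $\xi$ to $\xi a$, or an $a^{-1}$-step from $\xi a$ to $\xi$, \emph{uses} the vertex $\xi$. Suppose that a track avoids $o$, even after each $b$ is spelled out as $\beta^N$; this holds, for instance, if it avoids $A$. Then it has the following two properties.
\begin{enumerate}
\item[(T1)] Each step takes parent to parent and children to children. So the parents of its vertices form a track of the same word, and each child of $y$ starts a track consisting of children, which we call a \emph{lift}.
\item[(T2)] If the height is at most $n$, the bijection of children induced by each step is determined by $\cF_n$ and the variables of level $n$. If $\xi$ is free of level $n$, then $\sigma_\xi$ affects only the steps that use $\xi$. For such a step the bijection is uniformly distributed, given $\cF_n$ and the other variables of level $n$.
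\end{enumerate}

Our first lemma will provide free vertices at the top of a track.

\begin{lem}\label{peak}
Let $2\leq r\leq N$, and let $f$ be a reduced word in $a^{\pm1},c$. Suppose that a track of $f$ has $|\pr|\geq r$ at both ends and at every vertex it uses. Then, for some $i\in\Z$, either $f=a^i$ and $\pr\leq-r$ at both ends, or $f=(ac)^i$ and $\pr\geq r$ at both ends.
\end{lem}

\begin{proof}
The ancestors at level $r$ form a track of $f$ whose ends and used vertices lie in $\{o_{-r},o_r\}$. The four vertices $o_{\pm r},o_{\pm r}c$ are distinct. By \eqref{axis}, this track is a path without backtracking in a graph with two components. One component is an $a$-loop at $o_{-r}$ together with a $c$-edge to the leaf $o_{-r}c$. The other is a cycle of length two at $o_r$, labelled $ac$. The lemma follows.
\end{proof}

Next we show that short words have few fixed points.

\begin{lem}\label{few}
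There is a constant $K$ for which the following holds. Let $B_k$ be the event that some word $u$ in $a^{\pm1},b^{\pm1},c$, nontrivial in $\Gamma$ and with $\ell(u)\leq k^3$, has more than $\exp(K\log^2k)$ closed tracks of height at most $k$. Then $\Prob(B_k)\leq e^{-k^2}$ for all large $k$.
\end{lem}

\begin{proof}
In this proof $b$ is a single step, and we count only tracks of height at most $k$. Let $\Phi(L)$ be the largest number of closed tracks of a nontrivial word with $\ell\leq L$. Cyclic permutation and reduction increase neither $\ell$ nor the height of a closed track. So it suffices to consider words all of whose cyclic permutations are reduced. The only such nontrivial word with $\ell=0$ is $c$, so $\Phi(0)\leq q+2$.

Let $u$ be such a word with $1\leq\ell(u)\leq L\leq k^3$. Its length $m$ is at most $2k^3$. Call a closed track $y_0,\dots,y_m=y_0$ \emph{degenerate} if it meets $A$ or if $y_0,\dots,y_{m-1}$ are not distinct. A repeated vertex cuts the track into closed tracks of two nonempty reduced words, one of which has $\ell\leq L/2$. A track is determined by its vertex at any one time, so the number of degenerate tracks is at most
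\[E=2k^3(2k+1)+4k^6\,\Phi(\lfloor L/2\rfloor).\]

Call a nondegenerate closed track of height $h$ \emph{active} if it uses a free vertex of level $h$. It then uses that vertex exactly once. Let $X_h$ be the number of active tracks of height $h$, and let $Y_h$ be the number of their lifts that are closed. Condition on $\cF_h$, which determines these active tracks. By (T2), each of them induces a uniform permutation of the children of $y_0$, and a uniform permutation has one fixed point on average. So $Y_h$ has mean $X_h$. Moreover, $Y_h$ depends on at most $mX_h$ variables of level $h$. Changing one of them changes $Y_h$ by at most $qm$, because at most $m$ tracks use a given vertex.

McDiarmid's inequality \cite{McDiarmid} says that a function of $M$ independent variables, each of which affects it by at most $\Delta$, exceeds its mean by $t$ with probability at most $\exp(-2t^2/(M\Delta^2))$. Take $t=X_h/k+k^{14}$, so that $t^2\geq4k^{13}X_h$. We find that
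\begin{equation}\label{conc}
Y_h\leq(1+1/k)X_h+k^{14}
\end{equation}
fails with probability at most $\exp(-k^4/q^2)$. There are at most $5^{2k^3+1}$ words to consider. So, outside an event of probability at most $e^{-k^2}$, the bound \eqref{conc} holds for all of them and all $h<k$. Assume this from now on.

The parent of an active track is active or degenerate. Hence $X_0=0$ and $X_{h+1}\leq Y_h+(q+1)E$. It follows that the number of active or degenerate tracks is at most
\begin{equation}\label{count}
E+3k^2\big(k^{14}+(q+1)E\big).
\end{equation}

Now take a closed track which is neither active nor degenerate. Every vertex that it uses at its top level has $|\pr|\geq D+1$. Suppose first that $u$ contains $b^{\pm1}$. Each $b^{\pm1}$-step changes the level, and its higher end has $|\pr|\geq D+1$. Apply Lemma \ref{peak}, with $r=D+1$, to a word read at the top level between two cyclically consecutive letters $b^{\pm1}$. This gives a cyclic subword $b^{-1}a^ib$ or $b(ac)^ib^{-1}$ of $u$, which is impossible.

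So $u$ is a word in $a^{\pm1},c$. Permute it cyclically so that the track uses $y_0$. By Lemma \ref{peak}, either $u=a^i$ and $\pr(y_0)<-D$, or $u=(ac)^i$ and $\pr(y_0)>D$. In the first case $y_0b$ is fixed by $(ac)^i$, has smaller level than $y_0$, and has $\pr(y_0b)\leq D$. The closed track of $(ac)^i$ from $y_0b$ uses $y_0b$, so by what we have just shown it is active or degenerate. In the second case the same is true of the track of $a^i$ from $y_0b^{-1}$. The number of these remaining tracks is therefore at most $m$ times the bound \eqref{count}.

Altogether $\Phi(L)\leq k^{O(1)}\big(1+\Phi(\lfloor L/2\rfloor)\big)$. Iterating this $O(\log k)$ times proves the lemma.
\end{proof}

Let $R_k$ be the event that $\Prob(B_k\mid\cF_n)\leq2^{-k}$ for all $0\leq n\leq k$. By Markov's inequality, for large $k$,
\begin{equation}\label{Rk}
\Prob(R_k\text{ fails})\leq(k+1)2^ke^{-k^2}.
\end{equation}

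From now on we spell out $b$ as $\beta^N$. A word in $a^{\pm1},\beta^{\pm1},c$ is \emph{admissible} if it is a subword of a reduced word spelled out in this way, and $\len$ denotes its length. The next lemma says that repeated lifts of a track are exponentially unlikely to join two prescribed vertices.

\begin{lem}\label{hit}
Let $k$ be large, let $n_0\leq 2k/3+2$, and condition on $\cF_{n_0}$. Fix vertices $x_{n_0},x'_{n_0}$ and an admissible word $v$ with $\len(v)\leq k^3$. Suppose that the track of $v$ from $x_{n_0}$ avoids $o$, has height $n_0$, and uses a free vertex of level $n_0$. For $n_0\leq n<k$, let $x_{n+1}$ and $x'_{n+1}$ be $\cF_n$-measurable children of $x_n$ and $x'_n$ respectively. Then
\[\Prob\big(R_k\text{ holds and }x_kv=x'_k\mid\cF_{n_0}\big)\leq e^{-k/20}.\]
\end{lem}

\begin{proof}
Let $P_n$ be the track of $v$ from $x_n$. It has height $n$ and is $\cF_n$-measurable, and $P_{n+1}$ is a lift of it. Let step $\tau$ be the first step of $P_{n_0}$ to use a free vertex of level $n_0$. Say that step $\tau$ of $P_n$ goes from $y_n$ to $z_n$ and uses $\xi_n$. Then $\xi_n$ is free of level $n$, and no earlier step uses it.

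Let $\cG_n$ be generated by $\cF_n$ and the variables of level $n$ other than $\sigma_{\xi_n}$. By (T2), the vertex $y_{n+1}$ is $\cG_n$-measurable, whereas $z_{n+1}$ is a uniform child of $z_n$ given $\cG_n$. More generally, (T1) and (T2) give the following.
\begin{enumerate}
\item[$(*)$] Suppose that the track of a word $u$ from $z_n$ avoids $o$, has height at most $n$, and does not use $\xi_n$. Then for $n\leq i<k$, the vertex $z_{i+1}u$ is a uniform child of $z_iu$, given $\cG_i$.
\end{enumerate}

If $x_nv=x'_n$, let $\mu_n$ be the number of steps of $P_n$ that use $\xi_n$. Otherwise let $\mu_n=0$. This sequence is nonincreasing. Put $s=\lfloor\sqrt k\rfloor$. We claim that if $n+2s\leq k$ and $\Prob(B_k\mid\cF_n)\leq2^{-k}$, then
\begin{equation}\label{block}
\Prob\big(\mu_{n+2s}>\tfrac34\mu_n\mid\cF_n\big)\leq2^{-s/2}.
\end{equation}

Condition on $\cF_n$. The case $\mu_n=0$ is trivial. If $\mu_n=1$, apply $(*)$ to the part $u$ of $v$ after step $\tau$. Since $x'_{i+1}$ is $\cG_i$-measurable, the probability that $z_iu=x'_i$ for all $n\leq i\leq n+s$ is at most $q^{-s}$, and \eqref{block} follows.

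Suppose that $\mu_n\geq2$, and call the steps that use $\xi_n$ \emph{crossings}. A crossing is \emph{forward} if it has the same letter as step $\tau$, and \emph{backward} otherwise. It \emph{survives} if the corresponding step of $P_{n+2s}$ uses $\xi_{n+2s}$. In that case, in each $P_i$ with $n\leq i\leq n+2s$, it goes from $y_i$ to $z_i$ if it is forward, and from $z_i$ to $y_i$ if it is backward.

Consider two consecutive crossings, with the word $u$ between them. We bound the probability that both survive. If both are forward, survival forces $z_iu=y_i$ for $n\leq i\leq n+2s$. If both are backward, it forces $z_iu^{-1}=y_i$. By $(*)$, the probability is at most $q^{-s}$ in either case.

Now let the first crossing be forward and the second backward. Then survival forces $z_{n+2s}u=z_{n+2s}$. The word $u$ lies between the letters $a^{\pm1}$ and $a^{\mp1}$, so it spells out a nonempty reduced word, and Lemma \ref{few} applies to it. However, $z_{n+2s}$ is not independent of the fixed set of $u$. We remove this dependence in two steps.

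First, let $S$ be the event that the track of $u$ from $z_{n+2s}$ uses a vertex with an ancestor in the orbit $\xi_{n+s}\langle b\rangle$. Fix an $a^{\pm1}$-step of $u$, and let $w_i$ be the vertex that it uses in the track from $z_i$. Suppose that $w_{n+2s}$ has an ancestor in $\xi_{n+s}\langle b\rangle$. This ancestor has level at least $n+s\geq|w_{n+s}|$, so it is $w_{n+s+t}$ for some $0\leq t\leq s$. Taking parents, which commutes with $b$ away from $A$, we get
\begin{equation}\label{shift}
w_{i+t}\in\xi_i\langle b\rangle\qquad(n\leq i\leq n+s).
\end{equation}
If $t=0$, then $|w_n|\leq n$ forces $w_n=\xi_n$, which is impossible between consecutive crossings. If $t\geq1$, then $\xi_{i+1}$ is $\cG_{i+t}$-measurable. By $(*)$, applied to a prefix of $u$, the vertex $w_{i+t+1}$ is a uniform child of $w_{i+t}$ given $\cG_{i+t}$. The children of a vertex outside $A$ lie in distinct $\langle b\rangle$-orbits, so \eqref{shift} has probability at most $q^{-s}$. Summing over $t$ and over the steps of $u$ gives $\Prob(S\mid\cF_n)\leq sk^3q^{-s}$.

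Second, form a new action by replacing the variables $\sigma_{\xi_i}$, for $n+s\leq i<n+2s$, with fresh uniform permutations. For such an $i$, condition on all the old and new variables of level less than $i$. These determine $\xi_i$ and $z_i$. The level $i$ variables of the new action are then independent and uniform. Given these too, $z_{i+1}$ is a uniform child of $z_i$, because it is decided by the discarded variable $\sigma_{\xi_i}$. By induction on $i$, given $\cF_{n+s}$, the new action has the same law as the old one, and $z_{n+2s}$ is independent of it and uniform on a set of $q^s$ vertices.

Outside $S$, the track of $u$ from $z_{n+2s}$ is the same for both actions, and its height is at most $k$. The event $B_k$ occurs for the new action with conditional probability at most $2^{-k}$. So the two crossings both survive with probability at most
\[\eta=\big(sk^3+\exp(K\log^2k)\big)q^{-s}+2^{-k}.\]

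There are fewer than $k^3$ pairs of consecutive crossings, and $k^3\eta\leq2^{-s/2}$ for large $k$. So with probability at least $1-2^{-s/2}$, two consecutive crossings both survive only if the first is backward and the second is forward. The first crossing of all is forward and survives, so the second does not survive. Also, no three consecutive crossings all survive. Hence at least $1+\lfloor(\mu_n-2)/3\rfloor\geq\mu_n/4$ crossings are lost. This proves \eqref{block}.

Finally, consider $M=\lfloor(k-n_0)/(2s)\rfloor$ successive blocks $[n,n+2s]$, starting at $n_0$. Call a block \emph{bad} if $\Prob(B_k\mid\cF_n)\leq2^{-k}$ and $\mu_{n+2s}>\frac34\mu_n$. Since $\mu_{n_0}\leq k^3$, if $R_k$ holds and $\mu_k\geq1$ then all but at most $\log_{4/3}(k^3)\leq11\log k$ blocks are bad. By \eqref{block}, and a union bound over the set of bad blocks, this has probability at most
\[2^M\,2^{-(s/2)(M-11\log k)}\leq2^{-k/12+o(k)}\leq e^{-k/20}.\qedhere\]
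\end{proof}

We can now control cancellation. An \emph{excursion} is an admissible word of length at least 2 whose track from $o$ returns to $o$ at the end, and not before. Its \emph{height} is the height of this track. The set of excursions of height at most $n$ is $\cF_n$-measurable.

An excursion of height $n+1$ has the form $\beta^{\pm1}Z\beta^{\pm1}$. By (T1), its track along $Z$ consists of children of the vertices of the track of $Z$ from $o$. The latter track is closed and has height $n$. Cutting it at its visits to $o$ writes $Z$ as a product of \emph{pieces}, each of which is a letter $a^{\pm1},c$ or an excursion of height at most $n$. So if $n\geq1$, the excursion has the form
\begin{equation}\label{frame}
\beta^{\pm1}X\,\gamma\,Y\beta^{\pm1},
\end{equation}
where $\gamma$ is an excursion of height $n$, and $X$ and $Y$ are possibly empty products of pieces. For any word $\gamma$, we call an admissible word of the form \eqref{frame} a \emph{framing} of $\gamma$.

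Every excursion of height $j\geq2$ uses a free vertex of level $j$. To see this, let $f$ be a word in $a^{\pm1},c$, possibly empty, which is read at level $j$ between two letters $\beta^{\pm1}$. If the step before $f$ and the step after $f$ had the same letter and $f$ were empty, the level could not be maximal there. So $f$ separates two maximal runs of $\beta^{\pm1}$. Each run either reaches an end of the excursion, or has length at least $N\geq3$. In the first case $|\pr|=j$ at the adjacent end of $f$, and in the second case maximality of the level gives $|\pr|\geq2$ there. A vertex of level $j$ which is not free also has $|\pr|\geq2$. So if $f$ used no free vertex, Lemma \ref{peak} with $r=2$ would give a subword $\beta^{-1}a^i\beta$ or $\beta(ac)^i\beta^{-1}$. Neither is admissible.

\begin{lem}\label{excursions}
There is a constant $C$ such that, with positive probability, every excursion $\gamma$ satisfies $\len(\gamma)\leq C\big(n_a(\gamma)+n_c(\gamma)\big)$.
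\end{lem}

\begin{proof}
Put $\delta=1/1000$, and let $0<\varepsilon<\delta/10$ be chosen below. Define the multiplicative weights
\[\wt_k(\gamma)=\varepsilon^{\,n_a(\gamma)+n_c(\gamma)}\exp\big(\delta(1+1/k)\len(\gamma)\big),\]
which decrease with $k$. Let $W_k$ be the sum of $\wt_k$ over the excursions of height $k$. We show that, with positive probability,
\begin{equation}\label{goal}
W_k\leq\delta^2e^{-k/100}
\end{equation}
for all $k\geq1$. Every excursion then has weight at most 1, and we may take $C=\delta^{-1}\log(1/\varepsilon)$.

Suppose that \eqref{goal} holds at all heights less than $k$, where $k\geq2$. Then the pieces of height less than $k$, including the three letters, have total $\wt_{k-1}$-weight at most $\delta$. Let $\gamma$ be a word beginning and ending with $\beta^{\pm1}$. If $X$ or $Y$ is empty in \eqref{frame}, admissibility determines the sign of the adjacent new letter. So summing over all framings of $\gamma$ by such pieces multiplies its weight by at most
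\begin{equation}\label{factor}
e^{4\delta}\Big(1+\frac{2\delta}{1-\delta}\Big)^2\leq e^{9\delta}.
\end{equation}
In particular, the excursions of height $k$ have total $\wt_{k-1}$-weight at most $e^{9\delta}W_{k-1}$, and so $W_k\leq e^{9\delta}W_{k-1}$. Also
\[W_1\leq4e^{4\delta}\sum_{m\geq1}(3\varepsilon e^{2\delta})^m.\]
Given any constant $k_0$, we can therefore choose $\varepsilon$, independently of $N$, so that \eqref{goal} always holds for $k\leq k_0$.

Now let $k>k_0$, with $k_0$ large. We bound the probability that $k$ is the first height at which \eqref{goal} fails. Put $j=\lceil2k/3\rceil$. An excursion of height $k$ is the last term of a chain of excursions $\gamma_j,\dots,\gamma_k$, in which $\gamma_n$ has height $n$ and $\gamma_{n+1}$ is a framing of $\gamma_n$. We divide the excursions of height $k$ into three classes.

The first class consists of those of length greater than $k^3$. For these $\wt_k\leq e^{-\delta k}\wt_{k-1}$, so they contribute at most $e^{-\delta k+9\delta}W_{k-1}$ to $W_k$.

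The second class consists of those for which some framing in the chain has a piece of height at least $j$. The words $\beta^{\pm1}X$ containing such a piece have total weight at most
\[2e^{2\delta}(1-\delta)^{-2}\sum_{j\leq i<k}W_i\leq e^{-j/100},\]
and the same holds for the words $Y\beta^{\pm1}$. So this class contributes at most
\[2k\,e^{9\delta(k-j)}e^{-j/100}\,W_j\leq2ke^{-k/3000}\cdot\delta^2e^{-k/100}.\]
For large $k$, each of the first two classes thus contributes at most $\frac13\delta^2e^{-k/100}$.

For the remaining class, condition on $\cF_j$, and assume only that \eqref{goal} holds up to height $j$. A \emph{candidate} is a chain of admissible words $\gamma_j,\dots,\gamma_k$ of length at most $k^3$, in which $\gamma_j$ is an excursion of height $j$ and each $\gamma_{n+1}$ is a framing of $\gamma_n$ by pieces of height less than $j$. The candidates are determined by $\cF_j$. By \eqref{factor}, the sum of $\wt_k(\gamma_k)$ over them is at most $e^{9\delta(k-j)}W_j\leq\delta^2$. Say that a candidate \emph{succeeds} if all of its terms are excursions. Every excursion in the remaining class is the last term of a successful candidate.

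Fix a candidate, and write $\gamma_n=p_n\gamma_jp'_n$. A prefix of $p_{n+1}$ is a product of at most $n+1-j$ letters $\beta^{\pm1}$, some elements fixing $o$, and at most one prefix of an excursion of height less than $j$. By the triangle inequality, the track of $p_{n+1}$ from $o$ has height at most $n$. Hence $op_{n+1}$ is $\cF_n$-measurable, and similarly so is $o(p'_{n+1})^{-1}$. If the candidate succeeds, then by (T1) these two vertices are children of $op_n$ and $o(p'_n)^{-1}$ respectively.

Condition further on $\cF_{j+1}$, which determines whether $\gamma_{j+1}$ is an excursion, and suppose that it is. The track of $\gamma_j$ from $op_{j+1}$ then consists of children of the vertices of its track from $o$. So it avoids $o$, has height $j+1$, and uses a free vertex of that level. Apply Lemma \ref{hit} with $v=\gamma_j$ and $n_0=j+1$. Take $x_{j+1}=op_{j+1}$, and let $x_{n+1}$ be $op_{n+1}$ if this is a child of $x_n$, and a child of $x_n$ chosen by a fixed rule otherwise. Define $x'_n$ from $o(p'_n)^{-1}$ in the same way. Success implies $x_k\gamma_j=x'_k$. So the probability that $R_k$ holds and the candidate succeeds is at most $e^{-k/20}$.

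By Markov's inequality, the probability that $R_k$ holds and the successful candidates have total weight greater than $\frac13\delta^2e^{-k/100}$ is at most $3e^{-k/25}$. By \eqref{Rk}, the probability that \eqref{goal} first fails at $k$ is therefore at most
\[3e^{-k/25}+(k+1)2^ke^{-k^2}.\]
The sum of these bounds over $k>k_0$ is less than 1 when $k_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Fix an action as in Lemma \ref{excursions}, and spell out a reduced word $u$. Cut its track from $o$ at the visits to $o$. If anything follows the last visit, it is one letter $\beta^{\pm1}$ and then a track that avoids $o$. Pass to the parent of that track, which starts at $o$, and repeat. This gives
\[u=Z_0\beta^{\pm1}Z_1\cdots\beta^{\pm1}Z_h,\qquad h=\dist(o,ou),\]
where each $Z_i$ is a product of excursions and letters $a^{\pm1},c$. The word $u$ has $Nn_b(u)$ letters $\beta^{\pm1}$, and by Lemma \ref{excursions} at most $C(n_a(u)+n_c(u))$ of them lie in these excursions. The other $h$ are the displayed ones.
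\end{proof}

\end{document}
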